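# Flows Through Capacitated Bicliques in Almost-Linear Time, with Applications to Preemptive Scheduling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many dense networks are unions of bicliques that have few vertices in total. When the arcs of the bicliques are uncapacitated, each biclique can be replaced by a star, and flows can be computed in time almost linear in the size of the compressed description. With finite capacities no sparse replacement exists, even approximately. We show that the same running time is nevertheless achievable. We give a deterministic algorithm for exact minimum-cost flow that runs in time $N^{1+o(1)}$, where $N$ is the total number of vertices of the bicliques and the data are polynomially bounded integers. The algorithm smooths the dual objective with an adaptive width at each vertex of a biclique. It represents the smoothed flow by a sparse gadget that changes as the dual solution moves.

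As a consequence, we decide in $n^{1+o(1)}$ time whether $n$ jobs with release times and deadlines can be scheduled preemptively on a given number of identical machines. To our knowledge this is the first subquadratic algorithm for the problem, which Horn reduced to maximum flow in 1974. We obtain the same bound for multiprocessor speed scaling and for exact densest subgraph in intersection graphs of boxes.

## 1 Introduction

A *biclique* in a directed graph consists of two vertex sets $A$ and $B$ and all arcs from $A$ to $B$. It has $|A||B|$ arcs but is described by $|A|+|B|$ vertices. Networks that come from intervals, geometric objects, or complements of sparse graphs often split into bicliques whose total description is much smaller than the number of arcs.

A classical example comes from scheduling. Suppose $n$ jobs, each with a processing time and a time window, must run on $m$ identical machines, with preemption and migration allowed. Horn [17] showed that feasibility is a maximum flow problem, with an arc from each job to each elementary time interval in its window. The capacities of these arcs prevent a job from running on two machines at once. The input consists of $O(n)$ numbers, while the network can have $\Theta(n^2)$ arcs.

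Can such a flow problem be solved exactly in time close to the size of its description? We show that it can.

### 1.1 Flow Algorithms and Graph Compression

Chen et al. [9] computed minimum-cost flows in time almost linear in the number of arcs. Van den Brand et al. [4] gave a deterministic algorithm that works on the dual, and Wice [24] recently obtained near-linear expected time. On Horn's network these results improve the classical $O(n^3)$ bound (see the survey [23]) to $\tilde O(n^2)$. No algorithm that writes out the network can go below quadratic time.

Feder and Motwani [10] accelerated matching algorithms by replacing bicliques with stars. Cabello et al. [6] combined this with [9] to solve geometric matching problems in time almost linear in the size of a biclique cover. Both need the capacities inside a biclique to be irrelevant. For finite capacities, Benson, Kleinberg and Veldt [3] approximate the cut function of an undirected clique within $1+\varepsilon$ by a sparse gadget on auxiliary vertices. This gives approximate minimum cuts in unions of cliques.

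A directed biclique has no such gadget. Let $|A|=|B|=k$, and suppose a gadget with $t$ arcs has cut values between $h(S)=|S\cap A||B\setminus S|$ and $\gamma h(S)$. It carries $k^2$ units of flow from $A$ to $B$. Hence some path from an $a\in A$ to a $b\in B$, with only auxiliary interior vertices, has bottleneck at least $k^2/t$. Since $h(\{a\}\cup(B\setminus\{b\}))=1$, we get $t\ge k^2/\gamma$.

### 1.2 The Present Work: Exact Flows in Block Networks

A *block* consists of two nonempty sets $A$ and $B$ of *ports*. Each port $i$ has a vertex $v(i)\in V$, an integer cost $c_i$, and a positive integer weight $u_i$. For every $a\in A$ and $b\in B$, the block has an arc from $v(a)$ to $v(b)$ with capacity $u_au_b$ and cost $c_a+c_b$.

A *block network* is a list of blocks together with integer supplies $d\in\mathbb Z^V$ that sum to zero. Arcs of different blocks are distinct, and an ordinary arc is a block with two ports. The *size* of the network is $N=|V|+\sum(|A|+|B|)$. We describe a flow by its *totals*: $z_i$ is the flow on all arcs at port $i$.

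**Theorem 1.1.** *Given a block network of size $N$ with data bounded by $N^{O(1)}$, a deterministic algorithm runs in time $N^{1+o(1)}$ and either reports infeasibility or returns optimal integral dual potentials and the totals of an integral minimum-cost flow. In particular, it finds maximum flow values and minimum $s$-$t$ cuts.*

### 1.3 Our Approach: Adaptive Smoothing and Moving Gadgets

Dual potentials place the ports of a block on a line. Up to an affine term, the block contributes the sum of the distances between its two sides to the dual objective. We smooth these distances, giving each port a width that adapts to the density of ports around it. The smoothing error is then governed by the number of ports instead of the number of arcs.

Arcs between distant ports are almost full or almost empty, and nearby ports can be grouped around auxiliary hubs. This gives a sparse gadget that is valid near the current potentials. We improve the potentials by shifting cuts of the gadget, and we charge its repair to the progress made.

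Descent along min-ratio cuts, and the data structure that finds them, are due to [4], building on [9]. Li [20] and Li and Wice [21] also use this data structure outside its original setting. The principle of reweighting a barrier so that its error depends on the number of vertices is due to Lee and Sidford [19]. Lazily maintained gradients appear in [5]. Our hubs are in the spirit of well-separated pair decompositions [7] and kinetic data structures [2]. The new ingredients are the smoothing, an inequality showing that it leaves enough spare capacity (Lemma 3.2), and the moving gadget.

### 1.4 Applications to Scheduling and Implicit Graphs

Throughout, numerical data are polynomially bounded integers.

**Theorem 1.2.** *For $n$ preemptive jobs with release times and deadlines on any number of identical machines, each of the following can be computed deterministically in time $n^{1+o(1)}$:*

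1. *whether a feasible schedule exists, and the minimum number of machines;*
2. *the minimum possible maximum lateness;*
3. *the job speeds in a minimum-energy schedule, when speed $s$ uses power $s^\gamma$ for some $\gamma>1$.*

*On uniform machines with $k$ distinct speeds, feasibility can be decided in time $(nk)^{1+o(1)}$.*

The third problem is multiprocessor speed scaling with migration [1, 22]. Our other application concerns graphs given by a geometric representation. Har-Peled and Rahul [16] gave near-linear time approximations for densest subgraph in this setting, noting that existing algorithms take time at least proportional to the number of edges.

**Theorem 1.3.** *Minimum-cost flows, with capacities $u_au_b$ and costs $c_a+c_b$, and exact densest subgraphs can be computed in time $n^{1+o(1)}$ in the intersection graph of $n$ axis-parallel boxes in fixed dimension. For $n$ unit disks in the plane the time is $n^{4/3+o(1)}$.*

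| Problem | Explicit network, using [24] | This paper |
|---|---|---|
| Minimum-cost flow in a block network | $\tilde O(N^2)$ | $N^{1+o(1)}$ |
| Deadline feasibility, identical machines | $\tilde O(n^2)$ | $n^{1+o(1)}$ |
| Deadline feasibility, $k$ speeds | $\tilde O(n^2k)$ | $(nk)^{1+o(1)}$ |
| Multiprocessor speed scaling | $\tilde O(n^2)$ | $n^{1+o(1)}$ |
| Densest subgraph, boxes | $\tilde O(n^2)$ | $n^{1+o(1)}$ |
| Densest subgraph, unit disks | $\tilde O(n^2)$ | $n^{4/3+o(1)}$ |

## 2 The Block Flow Problem and Its Dual

We assume that $N$ is sufficiently large. Writing the weights in binary splits each block into $O(\log^2N)$ blocks, each with a single arc capacity $\bar u$. We assume this form from now on.

Add a root $o$ and arcs in both directions between $o$ and every vertex. These arcs have capacity $M_0=\|d\|_1+1$ and cost $C_0=1+|V|\max|c_a+c_b|$. The new instance is feasible, and an optimal flow uses a root arc exactly when the original instance is infeasible.

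**The dual objective.** Potentials $y\in\mathbb R^V$ give each port a *position*: $p_a=y_{v(a)}-c_a$ for $a\in A$, and $p_b=y_{v(b)}+c_b$ for $b\in B$. Put $x_{ab}=p_a-p_b$ and
$$F(y)=2\sum_{\text{arcs}}\bar u\max(x_{ab},0)-2\langle d,y\rangle=F_0(y)+\sum_{\text{arcs}}\bar u|x_{ab}|,$$
where $F_0$ is affine. By linear programming duality, $F^*=\min F$ is $-2$ times the optimal cost. Every feasible flow $X$ satisfies
$$F(y)+2\operatorname{cost}(X)=\sum_{\text{arcs}}\bigl(\bar u|x_{ab}|-(2X_{ab}-\bar u)x_{ab}\bigr).\tag{1}$$

Let $\mu_0=N^{O(1)}$ be a power of two with $\mu_0\ge\max(1,F(0)-F^*)$. The function $F$ is translation invariant, and $F(y)\ge2\|y\|_\infty-2M_0C_0$ when $y_o=0$. So there is an $R=N^{O(1)}$ such that all positions lie in an interval of length $R$ whenever $F(y)\le F^*+\mu_0N^2$.

Most of the paper is devoted to the following lemma, which describes one *phase* of the algorithm.

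**Lemma 2.1.** *Let $\mu\in[N^{-4},\mu_0]$ be a power of two, and suppose $F(y)-F^*\le2\mu N\log^5N$. In time $N^{1+o(1)}$ we can compute potentials $y'$ and the totals of a feasible flow $X$ with $F(y')+2\operatorname{cost}(X)\le\mu N\log^5N$.*

**Tools.** We use the deterministic almost-linear time algorithm for minimum-cost flow in explicit graphs from [4]. We also use the following data structure from that paper. For an undirected capacitated graph $H$, write $\|\Delta\|_H=\sum_{e=vv'}\operatorname{cap}(e)|\Delta_v-\Delta_{v'}|$.

**Theorem 2.2** ([4, Definition 5.2 and Theorem 5.4]). *Let $H$ have at most $m$ vertices and edges, with capacities between $m^{-O(1)}$ and $m^{O(1)}$. Let its vertices carry potentials $y$ and a gradient $\hat g$ that sums to zero, and let $0<\delta<1$. There is a deterministic data structure that supports inserting and deleting edges, moving gradient between two vertices, and reading a potential. After each update it returns numbers $\gamma,\kappa$ such that an implicit vertex set $S$ satisfies*
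$$\langle\hat g,\mathbf 1_S\rangle=\gamma,\qquad\|\mathbf 1_S\|_H\le\kappa,\qquad\frac\gamma\kappa\le\frac1\alpha\min_\Delta\frac{\langle\hat g,\Delta\rangle}{\|\Delta\|_H},$$
*where $\alpha=m^{o(1)}$. It also supports a* toggle, *which adds $\eta\mathbf 1_S$ to $y$ for a given $0<\eta\le1/\kappa$. A toggle reports a set of edges that includes every edge whose capacity times potential difference has changed by at least $\delta$ since its insertion or last report. For $T$ operations, the running time and the number of reports are at most $(m+T/\delta)m^{o(1)}$.*

We describe the algorithm in real arithmetic. All quantities have polynomial range and all thresholds have slack, so $O(\log N)$ bits suffice. The values $\tilde\sigma$ of Section 4 are rounded to a common dyadic grid, which makes the gradient bookkeeping and flow conservation exact.

## 3 Smoothing via Adaptive Widths

### 3.1 The Smoothed Objective

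Fix $\mu$. Split each block into $O(\log N)$ parallel *layers* with arc capacities $u=2^{-1}\bar u/\mu,\,2^{-2}\bar u/\mu,\ldots$, stopping once $u\le1/(N^2R)$. Repeat the last layer, so that the capacities sum to $\bar u/\mu$. A copy of a port in a layer is a *point*, and a copy of an arc is a *pair*. There are $\nu=O(N\log N)$ points.

Each point $i$ has a *width* $w_i>0$. For a pair $ab$ put $w_{ab}=w_a+w_b$. Define the *slack* and *signed flow* of the pair, and the *load* of a point, by
$$\sigma_{ab}=u\,e^{-|x_{ab}|/w_{ab}},\qquad f_{ab}=\operatorname{sgn}(x_{ab})(u-\sigma_{ab}),\qquad\ell_i=\sum_j\sigma_{ij}.$$

All widths start at $w_{\min}=1/(N\max(1,\max u))$. Let $Z=N^{O(1)}$ be at least each of $\nu$, $2R$, $1/w_{\min}$ and $2/\min u$. Put
$$\Lambda=\lceil100\ln Z\rceil,\qquad\zeta=Z^{-20},\qquad\tau=1+1/\Lambda,\qquad L=2\Lambda^2.$$
Then $u(1+t)e^{-t}\le\zeta$ for $t\ge\Lambda/2$. The $O(\Lambda^2)$ numbers $w_{\min}\tau^j\le Z$, for $j\ge0$, are the *scales*. We decrease the function
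$$\Psi(y,w)=\frac{F(y)}\mu+\sum_{\text{pairs}}w_{ab}\sigma_{ab}+\sum_{\text{points}}\ln\frac Z{w_i}.$$

The derivative of $u|x|+uwe^{-|x|/w}$ in $x$ is the signed flow, so $\Psi$ is continuously differentiable in $y$. Writing $\Delta_i$ for $\Delta_{v(i)}$, its gradient $g$ satisfies
$$\langle g,\Delta\rangle=\frac{\langle\nabla F_0,\Delta\rangle}\mu+\sum_{\text{pairs}}f_{ab}(\Delta_a-\Delta_b).\tag{2}$$

We have $\Psi\ge F/\mu$, and initially $\Psi\le F^*/\mu+3N\log^5N$. As long as $\Psi$ decreases, positions therefore stay in an interval of length $R$.

**Lemma 3.1.** *If $w_i\ell_i\le2/\Lambda^2$, multiplying $w_i$ by $\tau$ lowers $\Psi$ by $\Omega(1/\Lambda)$. If $w_i\ell_i\ge\Lambda^2/2$, dividing $w_i$ by $\tau$ lowers $\Psi$ by $\Omega(w_i\ell_i/\Lambda)$. In both cases the new width is a scale, and each $\sigma_{ij}$ and $f_{ij}$ changes by $O(\sigma_{ij}w_i/w_{ij}+\zeta)$.*

The proof is a short calculation, given in Appendix A. Call the widths *balanced* if $1/L\le w_i\ell_i\le L$ for every point. In a last layer, balanced widths are at least $1/(LNu)\ge R$, and so
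$$\sigma_{ab}\ge u/e\quad\text{for every pair of a last layer.}\tag{3}$$

### 3.2 Slack Connects Nearby Points

Write $\|\Delta\|_\sigma=\sum_{\text{pairs}}\sigma_{ab}|\Delta_a-\Delta_b|$. The next lemma says that sufficiently narrow points in an interval $I$ can each exchange about $1/|I|$ units of flow through the slack. This is the purpose of the layers.

**Lemma 3.2.** *There is a $K_0=2^{O(\sqrt{\log N}\log\log N)}$ with the following property. Suppose the widths are balanced. Let $I$ be an interval with $|I|\le Z^2$, and let $P$ be the set of points of one layer that have position in $I$ and width at most $|I|$. Then every $\Delta\in\mathbb R^V$ satisfies*
$$\min_m\sum_{i\in P}|\Delta_i-m|\le K_0|I|\,\mathcal E.$$
*Here $\mathcal E$ is the contribution to $\|\Delta\|_\sigma$ of the pairs, in all layers of this block, that have an end within $K_0|I|$ of the center of $I$.*

*Proof.* Assume $P\neq\emptyset$. Let $p_0$ be the center of $I$, and let $A_\rho,B_\rho$ be the ports of the two sides within $\rho$ of $p_0$. Put $G=\Lambda^7$ and $D=2^{\sqrt{\log_2N}}$. Among the radii $\rho=|I|G^j$ with $j\ge0$, at most $1+\sqrt{\log_2N}$ satisfy $|A_{G\rho}|>D|A_\rho|$, and likewise for $B$. So for some $j=O(\sqrt{\log N})$,
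$$|A_{G\rho}|\le D|A_\rho|\quad\text{and}\quad|B_{G\rho}|\le D|B_\rho|.$$
Fix this $\rho$ and put $\theta=1/(4L\rho)$. Then $N\zeta\le\theta/4$.

In any layer, call a point *thin* if its width is at most $\rho$, and *wide* if its width exceeds $\Lambda^5\rho$. For a wide point put $t_i=|p_i-p_0|/w_i$ and $\pi_i=ue^{-t_i}$. Let $\Pi_A$ and $\Pi_B$ be the sums of $\pi_i$ over the wide points on each side of that layer. Let $\bar\sigma_{ab}$ be the slack of an arc summed over all layers. We need three facts, each of which also holds with the sides exchanged.

**(a)** *If $A_\rho$ has a thin point in some layer, then $u|B_{G\rho}|>\theta$ or $\Pi_B>\theta$ in that layer.*

Let $a$ be the thin point and write $t=|x_{ab}|/w_{ab}$. If $b$ is wide and $t\le\Lambda$, then $t_b\le t(1+\Lambda^{-5})+\Lambda^{-5}\le t+1$. Thus $\sigma_{ab}\le e\pi_b+\zeta$ for every wide $b$. If $b$ is neither wide nor in $B_{G\rho}$, then $t\ge\Lambda$. It follows that
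$$4\theta\le\ell_a\le u|B_{G\rho}|+e\Pi_B+N\zeta,$$
which implies the claim.

**(b)** *In every layer, $\min(\Pi_A,\Pi_B)\le\theta$.*

If there are wide points, take one with the smallest $t_i$, say $a\in A$. Every wide $b$ has $|x_{ab}|\le t_aw_a+t_bw_b\le t_bw_{ab}$, so $\sigma_{ab}\ge\pi_b$. Hence $\Pi_B\le\ell_a\le L/(\Lambda^5\rho)\le\theta$.

**(c)** *Let $M>0$. Suppose some layer has $uM>\theta$, and in each layer with $uM\le\theta$ at least one of $A_\rho,B_\rho$ has no thin point. Then $\bar\sigma_{ab}\ge\theta/(16M)$ on $A_\rho\times B_\rho$.*

If the last layer has $uM>\theta$, apply (3). Otherwise some layer has $\theta/2<uM\le\theta$. There, every pair in $A_\rho\times B_\rho$ has $w_{ab}>\rho$, so $\sigma_{ab}\ge u/e^2$.

**Connecting one side.** Suppose $P$ meets $A$. We claim that there are weights $\omega_b\ge0$, of total at least $\theta/(16D)$, with $\bar\sigma_{ab}\ge\omega_b$ for all $a\in A_\rho$ and $b\in B$.

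If $\Pi_B>\theta$ in some layer, take $\omega_b=\pi_b/e$ on its wide points. This works because $|x_{ab}|/w_{ab}\le t_b+1$. Otherwise (a) shows that $M=|B_{G\rho}|$ satisfies the hypotheses of (c), and we take $\omega_b=\theta/(16M)$ on $B_\rho$.

Let $m_A$ be the $\omega$-weighted mean of the $\Delta_b$. By convexity,
$$\sum_{a\in A_\rho}|\Delta_a-m_A|\le16D\,\mathcal E/\theta.\tag{4}$$
Together with its symmetric version, this settles the case where $P$ lies on one side.

**Connecting the two sides.** Suppose $P$ meets both sides, and assume $|A_\rho|\ge|B_\rho|$. By (a) and (b), the number $M=\max(|A_{G\rho}|,|B_{G\rho}|)\le D|A_\rho|$ satisfies the hypotheses of (c). Using (c) and (4),
$$\sum_{b\in B_\rho}|\Delta_b-m_A|\le\frac1{|A_\rho|}\sum_{a\in A_\rho,\,b\in B_\rho}\bigl(|\Delta_b-\Delta_a|+|\Delta_a-m_A|\bigr)\le32D\,\mathcal E/\theta.$$
In all cases the sum over $P$ is at most $192DL\rho\,\mathcal E$, as required. ∎

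## 4 Tracking the Smoothed Flow with a Sparse Gadget

This section uses an accuracy parameter $\varepsilon\le\Lambda^{-5}$ with $1/\varepsilon=N^{o(1)}$, which we fix in Section 5.

### 4.1 The Gadget and Its Approximation Properties

For each layer and scale $r$, let $P_r$ be the set of its points of width at most $r$. We keep a *caterpillar* on $P_r$. This is a path of auxiliary vertices called *hubs*, together with one *leg* from each point to a hub. The path is the *spine*, and every hub has at least one leg.

The position $p_h$ of a hub is its potential plus a constant chosen when the hub is created. Hubs appear on the spine in order of position. Each spine edge $e$ has a true gap $s_e$, the difference of its ends' positions, and a stored gap $\tilde s_e$. We maintain the following invariants.

- **(C1)** Every leg $ih$ has $|p_i-p_h|\le2\varepsilon r$.
- **(C2)** Every spine edge has $|s_e-\tilde s_e|\le2\varepsilon\tilde s_e$ and $\tilde s_e\ge\varepsilon^2r/2$.

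The *scale of a pair* $ab$ is $\max(w_a,w_b)$, and its *path* is the path from $a$ to $b$ in the caterpillar of that scale. Let $\tilde x_{ab}$ be the estimate of $x_{ab}$ given by the signed sum of the stored gaps on this path. The pair is *active* if $|\tilde x_{ab}|\le\Lambda w_{ab}$. Put
$$\tilde\sigma_{ab}=\begin{cases}u\,e^{-|\tilde x_{ab}|/w_{ab}}&\text{if }ab\text{ is active,}\\0&\text{otherwise,}\end{cases}\qquad\tilde f_{ab}=\operatorname{sgn}(\tilde x_{ab})(u-\tilde\sigma_{ab}).$$
Define $\tilde g$ by (2) with $\tilde f$ in place of $f$. Both $g$ and $\tilde g$ are zero on hubs. For a caterpillar edge $e$, let $\tilde\ell_e$ be the sum of $\tilde\sigma$ over the pairs whose path contains $e$. Quantities for individual pairs are never stored.

**The graph $H$.** Put $\beta_e=1/r$ for a leg and $\beta_e=1/(r+\tilde s_e)$ for a spine edge. Identify each point with its vertex in $V$. Each caterpillar edge gives two parallel edges of $H$: a *sensor* of capacity $\beta_e$, and a *carrier* of capacity $\beta_e+\hat\ell_e$. The stored loads $\hat\ell_e$ and the stored gradient $\hat g$ satisfy a third invariant.

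- **(C3)** We have $\hat\ell_e=\tilde\ell_e$ on spine edges and $|\hat\ell_e-\tilde\ell_e|\le\varepsilon/r$ on legs. Also $\hat g-\tilde g=\sum_{\text{legs }e=ih}\xi_e(\mathbf 1_h-\mathbf 1_{v(i)})$, where $|\xi_e|\le\varepsilon/r$.

Hubs are drawn from a fixed pool. An unused hub has gradient zero and hangs from the root by a unit edge. Thus $H$ is connected and has $N\Lambda^{O(1)}$ vertices and edges.

**Lemma 4.1.** *The error $|f_{ab}-\tilde f_{ab}|+|\sigma_{ab}-\tilde\sigma_{ab}|$ is $O(\varepsilon\Lambda)\tilde\sigma_{ab}$ for an active pair, and equals $2\sigma_{ab}\le2\zeta$ for an inactive pair. Moreover, for all $\Delta$,*
$$|\langle\tilde g-\hat g,\Delta\rangle|\le\varepsilon\|\Delta\|_H,\qquad|\langle g-\hat g,\Delta\rangle|=O(\varepsilon\Lambda)\|\Delta\|_H.$$

*Proof.* By (C1) and (C2), $|x_{ab}-\tilde x_{ab}|\le4\varepsilon w_{ab}+2\varepsilon|\tilde x_{ab}|$. The derivatives of $f$ and $\sigma$ in $x$ have absolute value $\sigma/w_{ab}$, which gives the bound for active pairs. For an inactive pair, $x_{ab}$ has the sign of $\tilde x_{ab}$, and $|x_{ab}|\ge\Lambda w_{ab}/2$.

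The bound on $\tilde g-\hat g$ follows from (C3). Summing along paths gives $\|\Delta\|_{\tilde\sigma}\le\|\Delta\|_H$, which handles the contribution of active pairs to $g-\tilde g$. Sensors have capacity $\Omega(1/Z)$, so the at most $Z^2$ inactive pairs contribute $O(Z^3\zeta)\|\Delta\|_H$. ∎

Conversely, the slack can simulate $H$. It is essential that the loss here does not depend on $\varepsilon$.

**Lemma 4.2.** *There is a $K=K_0^2\Lambda^{O(1)}$, independent of $\varepsilon$, such that when the widths are balanced, every $\Delta\in\mathbb R^V$ extends to the hubs with $\|\Delta\|_H\le K\|\Delta\|_{\tilde\sigma}$.*

*Proof.* Unused hubs take the value of the root. Fix a caterpillar of scale $r$, and let $E$ be the contribution of its block to $\|\Delta\|_\sigma$. For $r\le\rho\le Z^2/4$ and $k\in\mathbb Z$, put $I_{\rho,k}=[(k-2)\rho,(k+2)\rho]$ and
$$O_{\rho,k}=\min_m\sum_{i\in P_r,\ p_i\in I_{\rho,k}}|\Delta_i-m|.$$
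When Lemma 3.2 is applied to these intervals, each pair is counted $O(K_0)$ times. Hence
$$\sum_kO_{\rho,k}=O(K_0^2\rho E).\tag{5}$$

Let $\rho_0=4\Lambda r$, and let $m_k$ attain $O_{\rho_0,k}$. Give each hub in $[k\rho_0,(k+1)\rho_0)$ the value $m_k$. For $i\in P_r$, let $D_i$ be the maximum of $|\Delta_i-m_k|$ over all $k$ with $p_i\in I_{\rho_0,k}$. Then $|\Delta_i-\Delta_h|\le D_i$ for every hub within $\rho_0$ of $p_i$, and (5) gives
$$\sum_iD_i/r=O(K_0^2\Lambda E).\tag{6}$$
Write $\Delta_e$ for the difference across an edge $e$. It suffices to bound $\sum_e(\beta_e+\tilde\ell_e)|\Delta_e|$. The terms $\beta_e$ on legs are covered by (6).

*Loads.* Take an active pair $ij$ of scale $r$, with $w_i=r$. The hubs on its path lie within $\rho_0$ of $p_i$ and span less than $\rho_0$, so their value changes at most once. The sum of $|\Delta_e|$ along the path is therefore at most $|\Delta_i-\Delta_j|+4D_i$. Since $\tilde\sigma\le2\sigma$ and $\ell_i\le L/r$, the load terms total at most $2E+8L\sum_iD_i/r$.

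*Spine sensors.* Take a spine edge with $\Delta_e\ne0$, and choose points $i,j$ attached to its two ends. Let $\rho$ be the smallest of $\rho_0,2\rho_0,4\rho_0,\ldots$ that is at least $s_e$. Some $I_{\rho,k}$ contains both points, so
$$\beta_e|\Delta_e|\le(D_i+D_j)/r+O(\Lambda/\rho)\,O_{\rho,k}.$$
Each point is chosen at most twice. Each interval is chosen $O(1)$ times: if $\rho=\rho_0$ the edge crosses a multiple of $\rho_0$, and otherwise it has length more than $\rho/2$. Now apply (6), and apply (5) to each of the $O(\Lambda)$ values of $\rho$.

A block has $O(\Lambda^3)$ caterpillars, so $\|\Delta\|_H\le K_0^2\Lambda^{O(1)}\|\Delta\|_\sigma$. Finally, $\|\Delta\|_\sigma\le3\|\Delta\|_{\tilde\sigma}$. Indeed, active pairs have $\sigma\le2\tilde\sigma$. The inactive copies of an arc have total slack $O(\Lambda\zeta)$, while by (3) its copy in the last layer has $\tilde\sigma=\Omega(1/Z)$. ∎

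### 4.2 Repairing the Gadget

We store $H$ in the data structure of Theorem 2.2 with $\delta=\varepsilon^4$. Every toggle will change the potentials by a vector $\Delta$ with $\|\Delta\|_H\le\delta$. Reports about edges other than sensors are ignored.

**Placing a point.** To place $i$ in a caterpillar, search its spine by position, using a balanced tree. If some hub is within $3\varepsilon^2r$ of $p_i$, attach $i$ to it. Otherwise create a hub at $p_i$. If the new hub splits a spine edge, divide the stored gap in proportion to the true gaps. At an end of the spine, store the true gap.

A hub that loses its last leg is removed, and the stored gaps on its two sides are added. A width change places the point in one more caterpillar or removes it from one.

**Inspections.** The *weight* of a leg is $W_e=1+r\tilde\ell_e$, and the weight $W_h$ of a hub is the total weight of its legs. We inspect a caterpillar edge when it is created and when its sensor is reported. Waiting legs are inspected before waiting spine edges, and all inspections finish before the next toggle.

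- **Relocate.** If an inspected leg has $|p_i-p_h|>\varepsilon r$, place $i$ again.
- **Remeasure.** If an inspected spine edge has $|s_e-\tilde s_e|>\varepsilon\tilde s_e$, set $\tilde s_e=s_e$ and reinsert its sensor.
- **Merge.** If a remeasurement leaves $\tilde s_e<\varepsilon^2r$, immediately reattach all points of the lighter end of $e$ to the other end.

These rules preserve (C1) and (C2), including at every intermediate position during a toggle. Between inspections, the ends of an edge move by at most $2\delta/\beta_e$ relative to each other. This is $2\varepsilon^4r$ for a leg and at most $4\varepsilon^2\tilde s_e$ for a spine edge. A merge adds at most $\varepsilon^2r$ to the length of a leg, and that leg is inspected before the next merge. Splitting and joining gaps do not increase their largest relative error. Stored gaps are at least $\varepsilon^2r$, except just before a merge, when they are at least $(1-2\varepsilon)\varepsilon^2r$.

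**Lazy updates.** Two points of a caterpillar of scale $r$ are in the same *cell* if they have the same side, the same width, the same hub at scale $r$, and the same hub at scale $\tau r$ when that scale exists. By (C1) and (C2), an interval of length $O(\Lambda r)$ meets $(\Lambda/\varepsilon)^{O(1)}=N^{o(1)}$ cells.

An *elementary update* reattaches one point, remeasures one gap, or changes one width. It alters $\tilde f$ and $\tilde\sigma$ only on pairs that are active before or after it. Its *activity* is
$$\mathcal A=\sum_{\text{pairs}}r\,\bigl(|\text{change in }\tilde f|+|\text{change in }\tilde\sigma|\bigr),$$
where $r$ is the scale of the pair. A pair that changes scale counts as removing its old $\tilde\sigma$ and adding its new one.

The updated point, if there is one, and the loads of nearby spine edges are handled directly from the cell sizes. Hub weights are also computed from cell sizes. The effect on any other point depends only on its cells. For a pair that changes scale, this is ensured by the second hub in the definition of a cell. The effect is therefore a list of $N^{o(1)}$ *instructions*. Each adds a number $\xi$ to the gradient, or to the leg load, of every point in one cell $C$. Together they satisfy $\sum r|\xi||C|=O(\mathcal A)$.

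We defer each instruction by adding $\xi$ to a running sum kept by $C$. For a gradient instruction we also add $\xi|C|$ to $\hat g$ at the hub of $C$. Each point remembers the running sums at the time it joined the cell or was last settled. To *settle* a point, we move the gradient it is owed from the hub to its vertex, and we update its carrier. We settle a point when it leaves a cell. We settle a whole cell when the sum of $|\xi|$ since its last full settlement exceeds $\varepsilon/r$. This maintains (C3).

In a full settlement, points that joined since the previous one are charged to their arrival. Each other point accounts for at least $\varepsilon$ of the sum $\sum r|\xi||C|$. An elementary update thus takes amortized time $(1+\mathcal A)N^{o(1)}$.

### 4.3 Bounding the Cost of Repairs

**Lemma 4.3.** *Suppose a phase makes $T$ toggles, and let $T'$ be the sum of $1+w_i\ell_i$ over its width changes. Building and maintaining $H$ takes time $(N+T+T')N^{o(1)}$.*

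*Proof.* We build the caterpillars by placing the points one at a time. Initially all pairs have scale $w_{\min}$, so $\tilde g$ and the loads can be computed from nearby cell sizes and prefix counts along the spine. For the updates, consider the nonnegative quantity
$$\Xi=\Lambda^2\sum_{\text{legs }e=ih}W_e\frac{|p_i-p_h|}{\varepsilon r}+\sum_{\text{hubs}}W_h\log_2\frac{Z^5}{W_h}+\Lambda^3\sum_{\text{spine edges}}\tilde\ell_e|s_e-\tilde s_e|.$$
Initially $\Xi=N\Lambda^{O(1)}$. A toggle leaves the weights unchanged and raises $\Xi$ by at most $(\Lambda^2/\varepsilon+\Lambda^3)\delta\le1$.

Changing one $\tilde\sigma$ by $\xi$ changes two leg weights by $r|\xi|$. Also, the gap errors along the path of an active pair total $O(\varepsilon\Lambda r)$. So the changes to $\tilde\sigma$ in an update raise $\Xi$ by $O(\Lambda^2\mathcal A)$. We add this to the effect of the update with $\tilde\sigma$ held fixed.

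To bound the activity, note that shifting $\tilde x_{ab}$ by $t\le r$ changes $\tilde f_{ab}$ and $\tilde\sigma_{ab}$ by $O(t\tilde\sigma_{ab}/r+\zeta)$. The $\zeta$ terms contribute less than $Z^{-5}$ per update, and we omit them below. Splitting or joining spine edges does not increase the third term of $\Xi$.

*Relocating a leg of weight $W$.* The first term falls by at least $(1-3\varepsilon)\Lambda^2W$. The second rises by $O(\Lambda W)$. The paths at this point gain spine edges of total error $O(\varepsilon^2r)$, so the third rises by $O(\Lambda^3\varepsilon^2W)$. The activity is $O(\varepsilon W)$. In total, $\Xi$ falls by at least $W$.

*Merging a hub of weight $W$.* The second term falls by at least $W$, because the other hub is at least as heavy. The first rises by at most $\Lambda^2\varepsilon W$. The third does not rise, since the edge between the two hubs has just been remeasured. At most $W$ points move, and the activity is $O(\varepsilon^2W)$. In total, $\Xi$ falls by at least $W/2$.

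*Remeasuring an edge with error $t$.* If a pair crossing the edge is active before or after the update, then $t=O(\varepsilon\Lambda r)$. The activity is therefore $O(t\tilde\ell_e)$. The third term falls by $\Lambda^3t\tilde\ell_e$, so $\Xi$ falls by at least the activity.

*Changing a width $w_i$.* A pair $ij$ that changes scale has scale $O(w_i)$. By Lemmas 3.1 and 4.1 it contributes $O(w_i\sigma_{ij})$ to the activity. For any other pair at $i$, the value $\tilde x_{ij}$ is unchanged, and the calculation of Lemma 3.1 gives a contribution of $O(w_i\tilde\sigma_{ij})$. The activity is thus $O(1+w_i\ell_i)$, and $\Xi$ rises by $O(\Lambda^2(1+w_i\ell_i))$.

Every remeasurement follows a report or the creation of a spine edge, and each elementary update creates $O(1)$ edges. There are $(N+T)N^{o(1)}$ reports, since [4] bounds their number by $m^{o(1)}/\delta$ per toggle. The omitted $\zeta$ terms are therefore absorbed. It follows that the number of elementary updates and their total activity are both $(N+T+T')N^{o(1)}$. ∎

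## 5 From the Smoothed Objective to Exact Flows

### 5.1 Proof of Lemma 2.1

Put $q=1/(8\alpha K)$ and $\varepsilon=q/\Lambda^5$. Neither $\alpha$ nor $K$ depends on $\varepsilon$. For a point $i$, let $\hat\ell_i$ be the sum of the stored loads of its legs.

> **Algorithm 1 (one phase).** Set all widths to $w_{\min}$ and build $H$. Then repeat:
>
> 1. Carry out all inspections. While some point has $w_i\hat\ell_i<\Lambda^{-2}$ or $w_i\hat\ell_i>\Lambda^2$, respectively multiply or divide $w_i$ by $\tau$, and repair $H$.
> 2. Read $\gamma$ and $\kappa$. If $\gamma/\kappa>-q$, stop. Otherwise toggle with $\eta=\delta/\kappa$.

The test on a point is repeated only when $w_i$ or $\hat\ell_i$ changes.

**Running time.** We have $\sum_{r\ge w_i}\varepsilon/r=O(\varepsilon\Lambda/w_i)$. Together with (C3) and Lemma 4.1, this gives
$$w_i|\hat\ell_i-\ell_i|=O(\varepsilon\Lambda)(1+w_i\ell_i).$$
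So Lemma 3.1 applies to every width change, and the widths are balanced when Step 1 ends.

A toggle adds a vector $\Delta$ with $\|\Delta\|_H\le\delta$ and $\langle\hat g,\Delta\rangle\le-q\delta$. Lemma 4.1 holds along the whole step. Integrating the gradient shows that $\Psi$ falls by at least $q\delta/2$. Since $\Psi$ can fall by at most $3N\log^5N$ in total, both $T$ and $T'$ are $N^{1+o(1)}$. Lemma 4.3 then bounds the time.

**Recovering a flow.** When the algorithm stops, $\langle\hat g,\Delta\rangle\ge-\alpha q\|\Delta\|_H$ for all $\Delta$. By Lemmas 4.1 and 4.2,
$$\langle\tilde g,\Delta\rangle\ge-(\alpha q+\varepsilon)K\|\Delta\|_{\tilde\sigma}\ge-\tfrac14\|\Delta\|_{\tilde\sigma}\quad\text{for all }\Delta\in\mathbb R^V.\tag{7}$$

The active pairs split into products $C\times C'$ of two cells, on each of which $\tilde\sigma$ is constant, and $\sum(|C|+|C'|)=N^{1+o(1)}$. Replace each product by an undirected star. Its edges to $C$ have capacity $\tilde\sigma|C'|/4$, and its edges to $C'$ have capacity $\tilde\sigma|C|/4$. By the triangle inequality, the norm defined by these stars is at least $\frac14\|\cdot\|_{\tilde\sigma}$. By (7) and max-flow min-cut duality, they admit a flow with net outflow $-\tilde g$. We compute one with the static algorithm.

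In one star, let $\phi_a$ be the signed flow from $a\in C$ to the center, and $\phi_b$ the signed flow from the center to $b\in C'$. Let $\Phi$ be their common total. Put
$$\phi_{ab}=\frac{\phi_a}{|C'|}+\frac{\phi_b}{|C|}-\frac\Phi{|C||C'|},$$
and put $\phi_{ab}=0$ on inactive pairs. This matrix has row sums $\phi_a$ and column sums $\phi_b$, and $|\phi_{ab}|\le\frac34\tilde\sigma_{ab}$. Thus $|\tilde f+\phi|\le u$, and (2) vanishes when $f$ is replaced by $\tilde f+\phi$. Consequently
$$X_{ab}=\tfrac12\Bigl(\bar u+\mu\sum_{\text{layers}}(\tilde f_{ab}+\phi_{ab})\Bigr)$$
is a feasible flow. We keep the gradient accounts per point, so settling all cells gives its totals.

By (1) and Lemma 4.1,
$$\frac{F(y)+2\operatorname{cost}(X)}\mu\le3\sum_{\text{pairs}}\sigma_{ab}|x_{ab}|\le3\Lambda\sum_iw_i\ell_i+1=O(N\Lambda^4).$$
The second inequality treats pairs with $|x_{ab}|\le\Lambda w_{ab}$ separately from the rest. This proves Lemma 2.1. ∎

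### 5.2 Rounding the Totals

Although a block has no sparse gadget in general, it has an exact one once its totals are confined to a unit box.

**Lemma 5.1.** *Given the totals of a feasible flow, we can compute in time $N^{1+o(1)}$ the totals of an integral feasible flow of no greater cost.*

*Proof.* By Gale's theorem [13], a vector $z$ is realized by a flow in a block exactly when $z(A)=z(B)$ and
$$z(P)-z(B\setminus Q)\le\bar u|P||Q|\quad\text{for all }P\subseteq A,\ Q\subseteq B.\tag{8}$$
An integral $z$ is then realized by an integral flow.

Let $k_i$ be the floor of the given total at port $i$, and restrict $z_i$ to $[k_i,k_i+1]$. Within this box, for fixed $Q$, the violation of (8) is maximized by $P=\{a:k_a\ge\bar u|Q|\}$. For fixed $P$, it is maximized by $Q=\{b:k_b\ge\bar u|P|\}$. It therefore suffices to impose (8) for
$$P_j=\{a:k_a\ge\bar uj\},\qquad Q_j=\{b:k_b\ge\bar u|P_j|\},\qquad0\le j\le|B|.$$
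The sets $S_j=P_j\cup(B\setminus Q_j)$ form a decreasing chain.

Replace the block by nodes $h_{-1},h_0,\ldots,h_{|B|}$. Assign each port to $h_j$ for the largest $j$ such that $S_j$ contains it, or to $h_{-1}$ if there is none. A port $a\in A$ becomes an arc from $v(a)$ to its node, and a port $b\in B$ becomes an arc from its node to $v(b)$. The arc of port $i$ has cost $c_i$ and bounds $[k_i,k_i+1]$. Join $h_j$ to $h_{j-1}$ by an arc of capacity $\bar u|P_j||Q_j|$, and add a reverse arc of large capacity, both at cost zero.

The net flow from $h_j$ to $h_{j-1}$ is $z(P_j)-z(B\setminus Q_j)$. So this network realizes exactly the feasible totals in the box. After all blocks are replaced, it has $O(N)$ arcs and integral data. An integral minimum-cost flow in it gives the result. ∎

**Proof of Theorem 1.1.** Start from $y=0$ and apply Lemma 2.1 with $\mu=\mu_0,\mu_0/2,\ldots$ until $\mu\le N^{-3}$. After these $O(\log N)$ phases,
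$$F(y)+2\operatorname{cost}(X)<1/(|V|+1).$$
The cost of $X$ is less than one above the optimum, so Lemma 5.1 gives an optimal integral flow.

For the dual, let $t$ be uniform in $[0,1)$ and put $y^t_v=\lfloor y_v+t\rfloor$. Each difference $y_v-y_{v'}$ is rounded without bias to an adjacent integer. Since costs are integers, $\mathbb E\,F(y^t)=F(y)$. There are at most $|V|+1$ outcomes, and we find the most likely one by sorting. It satisfies $F(y^t)-F^*<1$, so it is optimal.

For maximum flow, add an arc from the sink to the source with large capacity and cost $-1$. By complementary slackness, the vertices whose potential is at least that of the source form a minimum cut. ∎

## 6 Scheduling and Implicit Graphs

We use the standard decomposition into dyadic intervals (see, for example, [8]). Suppose $n$ vertices are ordered, and each out-neighborhood is given as a disjoint union of intervals, with $t$ intervals in total. Split each interval into $O(\log n)$ dyadic intervals, and form one block for each dyadic interval. This partitions the arcs into blocks of total size $O((n+t)\log n)$.

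### 6.1 Proof of Theorem 1.2

**Feasibility.** The release times and deadlines cut time into fewer than $2n$ elementary intervals. Horn's network [17] has three kinds of arcs:

- from the source to each job, with capacity equal to its processing time;
- from a job to each interval $I$ in its window, with capacity $|I|$;
- from each interval $I$ to the sink, with capacity $m|I|$.

A schedule exists exactly when a maximum flow saturates the source arcs. The intervals in a window are consecutive, and the middle capacities have product form. The network is therefore a block network of size $O(n\log n)$, and Theorem 1.1 applies. Binary search gives the minimum number of machines.

For speeds $s_1>\dots>s_k>s_{k+1}=0$, let $m_l$ be the number of machines of speed at least $s_l$. The network of Federgruen and Groenevelt [11] replaces $I$ by $k$ nodes. The $l$th has capacity $(s_l-s_{l+1})|I|$ from each job whose window contains $I$, and capacity $m_l(s_l-s_{l+1})|I|$ to the sink. This is a block network of size $O(nk\log n)$.

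**Maximum lateness.** For a set $J$ of jobs, let $\varphi(J)$ be the integral over time of the minimum of $m$ and the number of windows of $J$ containing that time. The cut condition says that each $J$ has total processing time at most $\varphi(J)$. Shift all deadlines by $\lambda$. Between consecutive integers, $\varphi(J)$ is affine in $\lambda$, with integer coefficients and slope at most $n$. The optimal $\lambda$ thus has denominator at most $n$, and $O(\log n)$ feasibility tests determine it.

**Speed scaling.** Let job $j$ have work $\omega_j$. In an optimal schedule it runs at a constant speed $\omega_j/t_j$, where $t$ minimizes $\sum_jt_j(\omega_j/t_j)^\gamma$ over the polymatroid of $\varphi$ [1, 22]. This is the lexicographically optimal base for the weights $\omega$ [12]. Every minimizer of $\varphi(J)-\lambda\omega(J)$ contains all jobs with $t_j/\omega_j<\lambda$ and none with $t_j/\omega_j>\lambda$. Each ratio is a difference of two values of $\varphi$ divided by a sum of works, so $O(\log n)$ bits determine it.

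Such a minimizer is given by a minimum cut in Horn's network with source capacities $\lambda\omega_j$. These cuts can be chosen to be nested [14], so we bisect on $\lambda$ for all vertices at once. In each round the vertices form ordered classes, each with its own interval for $\lambda$. Each class needs one minimum cut, with earlier classes contracted into the source and later classes into the sink. Restricting the blocks to the classes does not increase their total size, and prefix sums within each block give the contracted arcs. One call to Theorem 1.1 therefore handles a whole round, and $O(\log n)$ rounds suffice. ∎

### 6.2 Proof of Theorem 1.3

Intersection of two boxes in $\mathbb R^d$ is a conjunction of $2d$ coordinate comparisons. A range tree therefore partitions the ordered intersecting pairs into bicliques of total size $O(n\log^{2d}n)$, in near-linear time. Katz and Sharir [18] partition the incidences between $n$ points and $n$ congruent disks into bicliques, with size and construction time $n^{4/3}\log^{O(1)}n$. This covers unit disk graphs. The loops in these partitions contribute only a known constant to the optimal cost. Theorem 1.1 now gives the bounds for flows.

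For densest subgraph we use Goldberg's reduction [15]. A set $S$ has density greater than $\lambda$ exactly when
$$\operatorname{cut}(S)+\sum_{v\in S}(2\lambda-\deg v)<0.$$
Degrees can be read from the bicliques. Minimizing the left side is a minimum cut problem with $O(n)$ additional arcs, and $O(\log n)$ values of $\lambda$ suffice. ∎

## 7 Conclusion and Discussion

We have shown that finite capacities do not prevent exact flow computation on a graph compressed into bicliques, even though no fixed sparse gadget can replace a capacitated biclique. This removes the quadratic cost of Horn's network from preemptive deadline scheduling.

The algorithm returns optimal values, cuts and port totals. It does not list the flow on each arc or write out a schedule. It also assumes polynomially bounded integer data. We leave open whether the subpolynomial overhead can be made polylogarithmic, as Wice [24] did for explicit graphs, and whether the factor $k$ for uniform machines is necessary.

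## Appendix A: Proof of Lemma 3.1

Write $t=|x|/w$ and $\sigma=ue^{-t}$. Then
$$\frac{\partial(w\sigma)}{\partial w}=(1+t)\sigma,\qquad\frac{\partial\sigma}{\partial w}=\frac{t\sigma}w.$$
During a width change, $w_{ij}$ moves by $\Theta(w_i/\Lambda)$, and by a factor of at most $\tau$. If initially $t\le2\Lambda$, then $t$ moves by at most 2, so $\sigma$ stays within a factor $e^2$ of its initial value. Otherwise $t\ge\Lambda$ throughout, and $(1+t)\sigma\le\zeta$. The second derivative formula now gives the bound on the changes in $\sigma_{ij}$ and $f_{ij}$.

Widening raises the middle term of $\Psi$ by $O(w_i\ell_i+Z^2\zeta)=O(\Lambda^{-2})$. It lowers the last term by $\ln\tau\ge1/(2\Lambda)$. Narrowing lowers the middle term by at least $w_i(\ell_i-N\zeta)/(e^2(\Lambda+1))$. It raises the last term by at most $1/\Lambda$. This gives the two claimed decreases.

At width $w_{\min}$ we have $w_i\ell_i\le1$, so the point is not narrowed. At a width of at least $\max(R,1/u)$ we have $w_i\ell_i\ge1/e$, so it is not widened. Hence all widths remain scales. ∎
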